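# Kalai's generalized upper bound conjecture and Björner's partial unimodality conjecture for arbitrary polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We strengthen Hinman's inequalities for the face numbers of convex polytopes in two ways. First, a $d$-polytope with at least as many facets as a cyclic $d$-polytope has at least as many faces of every dimension. This is Kalai's generalized upper bound conjecture. Second, we determine the infimum of $f_k/f_j$ over all $d$-polytopes for $0\le j<k\le\lceil d/2\rceil$. This proves Björner's conjecture that every $f$-vector increases on its first quarter and decreases on its last quarter. It also shows that $f$-vectors of $6$-polytopes are unimodal.

## 1. Introduction

Throughout, $P$ is a convex polytope of dimension $d\ge2$ and $f_k=f_k(P)$ is its number of $k$-faces. We write $C(n,d)$ for the cyclic $d$-polytope with $n>d$ vertices, and put
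$$m=\lfloor d/2\rfloor,\qquad \rho(d,k)=\frac12\left[\binom{\lceil d/2\rceil}{k}+\binom{\lfloor d/2\rfloor}{k}\right].$$

### Previous results

Answering a question of Bárány, Hinman [H1] proved that
$$f_k\ge\rho(d,k)\,f_0,\qquad f_k\ge\rho(d,d-k-1)\,f_{d-1}.\tag{1}$$
In [H2] he showed that cyclic polytopes and their polars attain these constants asymptotically. He also added a Grassmann-angle term, which gives the explicit bound
$$f_k\ge\rho(d,d-k-1)\,f_{d-1}+\binom{d-1}{k+1}\qquad(k\le d-3).\tag{2}$$
In [H3] he extended the second inequality in (1) to shellable, strongly regular CW spheres. Exact minima of $f_k$ are known when there are very few facets; see Xue [X] for at most $2d$ facets.

Two conjectures go beyond these results. To my knowledge both have remained open for general polytopes.

* **Kalai's generalized upper bound conjecture** ([Kal], as stated in [H2, Conjecture 1.2]). If $f_{d-1}(P)\ge f_{d-1}(C(n,d))$, then $f_k(P)\ge f_k(C(n,d))$ for all $k$. Kalai proved this for simplicial polytopes.
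* **Björner's conjecture** ([Bj1, Bj2]; see [Z2, Conjecture 2.2]). The $f$-vector increases on its first quarter and decreases on its last quarter. Björner proved this for simplicial, hence also simple, polytopes. Werner [Wer] observed that the case $f_1\le f_2$ for $d=6$ would give unimodality in that dimension, and that it did not follow from the known linear inequalities.

### New results

**Theorem A.** *Let $P$ be any $d$-polytope with $f_{d-1}(P)\ge f_{d-1}(C(n,d))$. Then for $0\le k\le d-1$,*
$$f_k(P)-f_k(C(n,d))\ \ge\ \rho(d,d-k-1)\,\bigl[f_{d-1}(P)-f_{d-1}(C(n,d))\bigr].$$
*In particular, Kalai's generalized upper bound conjecture holds.*

This gives the exact minimum of every $f_k$ whenever the number of facets is that of a cyclic polytope. Polarity gives the corresponding statement for vertices. For $d\ge4$ and $k\le d-3$, the identity in [H2, Lemma 3.1] turns Theorem A into
$$f_k\ge\rho(d,d-k-1)\,f_{d-1}+f_k(C(n,d-2)).$$
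With $d$ fixed and $n$ as large as allowed, the constant in (2) is thus replaced by a term of order $f_{d-1}^{\min(k+1,\,m-1)/m}$. This order is best possible.

**Theorem B.** *Let $P$ be any $d$-polytope, and put $\tilde f_k=f_k-\binom{d+1}{k+1}$. Then*
$$0\le\frac{\tilde f_0}{\rho(d,0)}\le\frac{\tilde f_1}{\rho(d,1)}\le\dots\le\frac{\tilde f_{\lceil d/2\rceil}}{\rho(d,\lceil d/2\rceil)}.$$
*The same chain holds with $f_k$ in place of $\tilde f_k$.*

Inequality (1) compares each term of the $f_k$-chain with the first term only. Theorem B gives $f_k/f_j\ge\rho(d,k)/\rho(d,j)$ for all $j<k\le\lceil d/2\rceil$. These constants are optimal, because polars of cyclic polytopes approach them [H2, Theorem 3.2]. For simple polytopes, the $f_k$-chain is Nikulin's inequality [N].

**Corollary C.** *For every $d$-polytope with $d\ge3$,*
$$f_0<f_1<\dots<f_{\lceil (d-1)/4\rceil},\qquad f_{\lfloor3(d-1)/4\rfloor}>\dots>f_{d-1}.$$
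*Thus Björner's conjecture holds. In particular, the $f$-vector of every $6$-polytope is unimodal.*

For simplicial polytopes, Björner [Bj3] also proved a variant of Kalai's theorem whose hypothesis concerns $f_r$ with $r<d-1$. That variant is not claimed here for general polytopes.

The proofs of Theorems A and B are independent. The first uses Green's hyperplane restriction theorem, and the second uses Karu's hard Lefschetz theorem.

## 2. Conventions

Assume $0\in\operatorname{int}P\subset\mathbb R^d$, and give $V=\mathbb R^{d+1}$ its standard inner product. Let $S=\bigoplus_sS_s$ be the ring of polynomial functions on $V$. We identify $u\in V$ with the linear form $\langle u,\cdot\rangle$, so that $S=\operatorname{Sym}V$.

Let $\Gamma\subset V$ be the cone over $P\times\{1\}$, and let $\mathcal V$ be the vertex set of $P\times\{1\}$. The letters $\tau,\sigma,\pi$ denote faces of $\Gamma$, including $0$ and $\Gamma$. The number of $r$-dimensional faces of $\Gamma$ is
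$$F_r=f_{r-1}(P).$$

We write $\tau\lessdot\sigma$ if $\tau$ is a facet of $\sigma$. In that case $n_{\tau\sigma}\in\operatorname{span}\sigma$ is the unit normal to $\tau$ pointing into $\sigma$. A vector $\xi$ *exposes* $\tau$ if $\langle\xi,\cdot\rangle$ is nonnegative on $\Gamma$ and vanishes there exactly on $\tau$. Such vectors form a nonempty open subset of $\tau^\perp$.

Write $P=\{x:\langle p_t,x\rangle\le1,\ 1\le t\le N\}$ with $N=f_{d-1}(P)$. The boundary of $\Gamma$ is the graph of $\ell=\max_t\langle p_t,\cdot\rangle$. Forgetting the last coordinate identifies the proper faces of $\Gamma$ with the cones of a complete fan in $\mathbb R^d$, the *face fan* of $P$. Its maximal cones are
$$K_t=\{x:\langle p_t,x\rangle=\ell(x)\}.$$

"Generic" means lying in a suitable nonempty Zariski-open set of bases or subspaces. Finite intersections of such sets are dense in the Euclidean topology.

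## 3. Proof of Theorem A

We construct numbers $H_0,\dots,H_{d-1}$ that behave like the partial sums of the $h$-vector of a simplicial polytope.

### 3.1. Laplace transforms of faces

For $\xi$ positive on $\mathcal V$, put
$$L_\sigma(\xi)=\int_\sigma e^{-\langle\xi,x\rangle}\,dx,$$
using Euclidean measure on $\operatorname{span}\sigma$. Triangulating $\sigma$ without new rays gives
$$L_\sigma(\xi)=\sum_T\frac{a_T}{\prod_{v\in T}\langle\xi,v\rangle},\qquad a_T>0,\tag{3}$$
where $T\subset\mathcal V$ runs over the generating sets of the maximal simplicial cones. Hence
$$q_\sigma(\xi)=L_\sigma(\xi)\prod_{v\in\mathcal V}\langle\xi,v\rangle$$
is a homogeneous polynomial of degree $f_0-\dim\sigma$.

The divergence theorem for the vector field $e^{-\langle\xi,x\rangle}u$ on $\sigma$ gives the standard identity (compare [Ba])
$$\langle\xi,u\rangle\,q_\sigma(\xi)=\sum_{\tau\lessdot\sigma}\langle u,n_{\tau\sigma}\rangle\,q_\tau(\xi)\qquad(u\in\operatorname{span}\sigma).\tag{4}$$

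For a space $U$ of forms of one degree, let $r_i(U)$ be the maximum of $\dim U|_\Xi$ over all $(i+1)$-dimensional linear subspaces $\Xi\subset V$. A generic $\Xi$ attains this maximum. Define
$$W=\operatorname{span}\{q_\sigma:\dim\sigma=d\},\qquad H_i=r_i(W)\quad(0\le i\le d-1).$$
When $P$ is simplicial, these $q_\sigma$ are specializations of the generators of the Alexander dual ideal studied in [ER].

**Lemma 3.1.** *For $1\le j\le d-1$,*
$$F_j\ge\sum_{i=0}^{d-1}\binom{d-1-i}{d-1-j}H_i.$$

*Proof.* Put $b(s,i)=r_i(S_sW)$ and $b(s,-1)=0$.

Let $\Xi$ be generic of dimension $j+1$. If $\dim\sigma\ge j+1$, then $\Xi\cap\sigma^\perp=0$. So every linear form on $\Xi$ equals $\langle\cdot,u\rangle$ for some $u\in\operatorname{span}\sigma$. Applying (4) $d-j$ times shows that $(S_{d-j}W)|_\Xi$ lies in the span of the $q_\tau|_\Xi$ with $\dim\tau=j$. Thus $F_j\ge b(d-j,j)$.

Now let $s\ge1$. Take a generic flag $\Xi'\subset\Xi$ of dimensions $i$ and $i+1$, and let the linear form $z$ on $\Xi$ define $\Xi'$. The kernel of the surjection $(S_sW)|_\Xi\to(S_sW)|_{\Xi'}$ contains $z\cdot(S_{s-1}W)|_\Xi$. Therefore
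$$b(s,i)\ge b(s-1,i)+b(s,i-1),$$
and so $b(s,j)\ge\sum_{i\le j}b(s-1,i)$. Since $b(0,i)=H_i$, induction on $s$ yields
$$b(s,j)\ge\sum_{i\le j}\binom{s-1+j-i}{s-1}H_i.$$
Take $s=d-j$. ∎

We use the following theorem ([G]; see also [BH, Theorem 4.2.12]).

**Green's theorem.** *Let $U$ be a subspace of the forms of degree $D\ge1$ on a finite-dimensional vector space over an infinite field. Write its codimension as $\sum_{t=e}^D\binom{c_t}{t}$ with $c_D>\dots>c_e\ge e\ge1$. Then the restriction of $U$ to a generic hyperplane has codimension at most $\sum_{t=e}^D\binom{c_t-1}{t}$ in the forms of degree $D$ on that hyperplane.*

**Lemma 3.2.** *Let $a\ge0$ be an integer and $1\le i\le d-1$. If $H_i\ge\binom{a+i}{i}$, then $H_{i-1}\ge\binom{a+i-1}{i-1}$.*

*Proof.* Choose $\Xi$ of dimension $i+1$ and a subspace $U\subset W|_\Xi$ of dimension exactly $\binom{a+i}{i}$. Its elements have degree $D=f_0-d\ge1$. Hence $a\le D$, and $U$ has codimension
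$$\binom{D+i}{i}-\binom{a+i}{i}=\sum_{t=a+1}^D\binom{t+i-1}{t}.$$
By Green's theorem (trivially if $a=D$), the restriction of $U$ to a generic hyperplane of $\Xi$ has codimension at most
$$\sum_{t=a+1}^D\binom{t+i-2}{t}=\binom{D+i-1}{i-1}-\binom{a+i-1}{i-1}.$$
Its dimension is therefore at least $\binom{a+i-1}{i-1}$. ∎

The next lemma replaces the Dehn–Sommerville equations. Its first step is in the spirit of Alon and Kalai [AK]. Its second step is a form of Hinman's key observation in [H1, Proposition 3.1].

**Lemma 3.3.** *For $0\le i\le d-1$, we have $H_i+H_{d-1-i}\ge N$.*

*Proof.* **Step 1.** Let $\sigma_1,\dots,\sigma_N$ be any ordering of the facets of $\Gamma$. Call $t$ *$i$-new* if $\sigma_t$ has a face of dimension at most $i$ that lies in no earlier facet. We claim that at most $H_i$ indices are $i$-new.

Put $W_t=\operatorname{span}(q_{\sigma_1},\dots,q_{\sigma_t})$, with $W_0=0$. It suffices to show that $r_i(W_t)>r_i(W_{t-1})$ whenever $t$ is $i$-new. Enlarging the given face if necessary, choose a face $\tau$ of $\sigma_t$ of dimension exactly $i$ that lies in no earlier facet.

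Consider the $(i+1)$-dimensional subspaces $\Xi$ that satisfy $\Xi+\tau^\perp=V$ and contain a vector exposing $\tau$. They form a nonempty Euclidean-open set, since the line $\Xi\cap\tau^\perp$ varies continuously. Choose such a $\Xi$ that also attains $r_i(W_{t-1})$.

Let $\xi\in\Xi$ expose $\tau$. Since $\Xi$ projects onto $\operatorname{span}\tau$, some $\zeta\in\Xi$ is positive on $\mathcal V\cap\tau$. For small $\varepsilon>0$, the number $\langle\xi+\varepsilon\zeta,v\rangle$ is positive for all $v\in\mathcal V$. It has order $\varepsilon$ if $v\in\tau$, and order $1$ otherwise.

For $s<t$ we have $\dim(\sigma_s\cap\tau)\le i-1$, so (3) gives
$$L_{\sigma_s}(\xi+\varepsilon\zeta)=O(\varepsilon^{1-i}).$$
The triangulation of $\sigma_t$ restricts to a triangulation of $\tau$, so some $T$ has $i$ elements in $\tau$. All terms of (3) are positive. Hence $L_{\sigma_t}(\xi+\varepsilon\zeta)$ is at least a positive constant times $\varepsilon^{-i}$. Thus $q_{\sigma_t}|_\Xi\notin W_{t-1}|_\Xi$, which proves the claim.

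**Step 2.** Work in the face fan. Choose $c\in\mathbb R^d$ and number the facets so that $\langle p_1,c\rangle<\dots<\langle p_N,c\rangle$. Fix $t$.

The cone $K_t$ is full-dimensional and pointed, so the polyhedron $K_t\cap(c+K_t)$ is nonempty and has a vertex $a$. Put $b=a-c\in K_t$. Let $\tau_a$ and $\tau_b$ be the faces of $K_t$ containing $a$ and $b$ in their relative interiors. Their spans meet only in $0$: for a common nonzero vector $w$, both points $a\pm\varepsilon w$ would lie in the polyhedron for small $\varepsilon$. Hence
$$\dim\tau_a+\dim\tau_b\le d.$$

If $a\in K_s$, then $\langle p_s-p_t,c\rangle=\langle p_t-p_s,b\rangle\ge0$, so $s\ge t$. If $b\in K_s$, then $\langle p_s-p_t,c\rangle=\langle p_s-p_t,a\rangle\le0$, so $s\le t$. Thus $\tau_a$ lies in no earlier facet, and $\tau_b$ lies in no later facet.

Either $\dim\tau_a\le i$ or $\dim\tau_b\le d-1-i$. So every facet is $i$-new for this order or $(d-1-i)$-new for the reverse order. Apply Step 1 to both orders. ∎

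### 3.2. Comparison with the cyclic polytope

The case $k=d-1$ of Theorem A is trivial, so let $k\le d-2$. Put
$$c_i=\binom{d-1-i}{d-2-k}\qquad(0\le i\le d-1).$$
This sequence is nonnegative and nonincreasing.

The $h$-vector of $C(n,d)$ satisfies $h_i=h_{d-i}$, and $h_i=\binom{n-d-1+i}{i}$ for $i\le m$. Moreover $f_k(C(n,d))=\sum_i\binom{d-i}{d-k-1}h_i$; see [Z1, Chapter 8]. The partial sums $H_i^*=h_0+\dots+h_i$ therefore satisfy
$$H_i^*=\binom{n-d+i}{i}\ \ (i\le m),\qquad H_i^*+H_{d-1-i}^*=f_{d-1}(C(n,d)),\qquad \sum_{i=0}^{d-1}c_iH_i^*=f_k(C(n,d)).$$

Put $\delta_i=H_i-H_i^*$ and $E=N-f_{d-1}(C(n,d))\ge0$. Lemmas 3.1 and 3.3 give
$$f_k(P)-f_k(C(n,d))\ge\sum_{i=0}^{d-1}c_i\delta_i,\qquad\delta_i+\delta_{d-1-i}\ge E.$$
In particular, $\delta_m\ge0$ or $\delta_{d-1-m}\ge0$. Both indices are at most $m$. So in either case Lemma 3.2, with $a=n-d$, shows that $\delta_i\ge0$ for all $i\le d-1-m=\lfloor(d-1)/2\rfloor$.

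For $i<d-1-i$ it follows that
$$c_i\delta_i+c_{d-1-i}\delta_{d-1-i}\ge c_{d-1-i}(\delta_i+\delta_{d-1-i})\ge c_{d-1-i}E.$$
If $d=2m$, summing gives
$$\sum_ic_i\delta_i\ge E\sum_{t=0}^{m-1}\binom{t}{d-2-k}=E\binom{m}{d-k-1}.$$
If $d=2m+1$, there is also a middle term, and $\delta_m\ge E/2$. Then
$$\sum_ic_i\delta_i\ge E\left[\binom{m}{d-k-1}+\frac12\binom{m}{d-k-2}\right].$$
In both cases the right side equals $\rho(d,d-k-1)E$. This proves Theorem A. ∎

## 4. Proof of Theorem B

We adapt Kalai's symmetric algebraic shifting [Kal] to a module that exists for every polytope.

### 4.1. A module that counts faces

Let $\Sigma$ be the fan of all faces of $\Gamma$, and let $\partial\Sigma=\Sigma\setminus\{\Gamma\}$. Write $[\sigma]$ for the fan of all faces of $\sigma$, and $\partial\sigma=[\sigma]\setminus\{\sigma\}$.

For a subfan $\Delta\subset\Sigma$, let $A(\Delta)$ be the graded $S$-module with generators $e_\sigma$ of degree $\dim\sigma$, for $\sigma\in\Delta$, and relations
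$$R_\tau(u)=u\,e_\tau-\sum_{\sigma\in\Delta,\ \tau\lessdot\sigma}\langle u,n_{\tau\sigma}\rangle\,e_\sigma\qquad(\tau\in\Delta,\ u\in\tau^\perp).$$
This is modelled on Brion's presentation of the equivariant Chow groups of a toric variety [Br], but no rationality is assumed.

Let $S^\sigma=\operatorname{Sym}(\operatorname{span}\sigma)\subset S$, so that $S=S^\sigma\oplus\sigma^\perp S$.

**Lemma 4.1.** *The natural map $\bigoplus_{\sigma\in\Delta}S^\sigma e_\sigma\to A(\Delta)$ is bijective.*

*Proof.* The relations rewrite $\tau^\perp Se_\tau$ in terms of higher-dimensional faces. This gives surjectivity by descending induction.

For injectivity we need an identity among the relations. Let $u,u'\in\tau^\perp$. For $\tau\lessdot\sigma\in\Delta$, put
$$w_\sigma=\langle u',n_{\tau\sigma}\rangle u-\langle u,n_{\tau\sigma}\rangle u'\in\sigma^\perp.$$
We claim that, in the free module on the $e_\sigma$,
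$$u'R_\tau(u)-uR_\tau(u')=\sum_{\sigma}w_\sigma e_\sigma=\sum_{\sigma}R_\sigma(w_\sigma).\tag{5}$$

The first equality is immediate. For the second, fix $\pi\supset\tau$ in $\Delta$ with $\dim\pi=\dim\tau+2$. Exactly two faces $\sigma$ lie strictly between them. The two pairs $(n_{\tau\sigma},n_{\sigma\pi})$ are oppositely oriented orthonormal bases of the plane $\tau^\perp\cap\operatorname{span}\pi$. The number $\langle w_\sigma,n_{\sigma\pi}\rangle$ is the value of a fixed alternating form on this pair. So the two contributions to the coefficient of $e_\pi$ cancel, proving (5).

Now suppose $z\in\bigoplus S^\sigma e_\sigma$ is an $S$-combination of relations $R_\tau(u)$ with $\dim\tau\ge j$. For each $\tau$ of dimension $j$, write its contribution as $\sum_ag_aR_\tau(u_a)$, where $(u_a)$ is a basis of $\tau^\perp$. The coefficient of $e_\tau$ in $z$ is
$$\sum_ag_au_a\in S^\tau\cap\tau^\perp S=0.$$
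By exactness of the Koszul complex, the contribution of $\tau$ is an $S$-combination of the elements $u_bR_\tau(u_a)-u_aR_\tau(u_b)$. By (5), $z$ is then a combination of relations with $\dim\tau\ge j+1$. Iterating gives $z=0$. ∎

Put $A=A(\Sigma)$.

**Lemma 4.2.** *Let $1\le r\le d+1$. Suppose $\theta_1,\dots,\theta_{r-1}\in V$ span $V/\tau^\perp$ for every face $\tau$ with $\dim\tau<r$, as generic vectors do. Then the $e_\sigma$ with $\dim\sigma=r$ form a basis of $\bigl(A/(\theta_1,\dots,\theta_{r-1})A\bigr)_r$.*

*Proof.* Let $A^{\ge j}$ be the submodule generated by the $e_\sigma$ with $\dim\sigma\ge j$. By Lemma 4.1,
$$A^{\ge j}/A^{\ge j+1}\cong\bigoplus_{\dim\tau=j}(S/\tau^\perp S)\,e_\tau.$$
Let $\mathsf H_0,\mathsf H_1$ denote Koszul homology with respect to $\theta_1,\dots,\theta_{r-1}$.

Consider a summand with $j<r$. After an invertible linear change, $j$ of the $\theta$'s are the variables of $S/\tau^\perp S$, and the other $r-1-j$ act as zero. So $\mathsf H_0$ is concentrated in degree $j$ and $\mathsf H_1$ in degree $j+1$, with $\mathsf H_1=0$ if $j=r-1$. Both therefore vanish in degree $r$.

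By the long exact sequences, the same vanishing holds for $A/A^{\ge r}$. Hence
$$\mathsf H_0(A)_r\cong\mathsf H_0(A^{\ge r})_r=\bigoplus_{\dim\sigma=r}\mathbb Re_\sigma.\qquad∎$$

### 4.2. A Lefschetz property

Topologize $\partial\Sigma$ by declaring its subfans open. For $\Delta'\subset\Delta$, killing the $e_\sigma$ with $\sigma\notin\Delta'$ defines an $S$-linear map $A(\Delta)\to A(\Delta')$. In the decomposition of Lemma 4.1 it is a coordinate projection. Thus $\Delta\mapsto A(\Delta)$ is a sheaf with surjective restriction maps. The defining relations also show that $\sigma^\perp$ annihilates $A([\sigma])$.

Let $x_1,\dots,x_{d+1}$ be the standard basis of $V=S_1$. On the face fan, $x_1,\dots,x_d$ span the global linear functions, and $x_{d+1}$ becomes the strictly convex conewise linear function $\ell$.

We use the following published facts about the intersection cohomology sheaf $\mathcal L$ of this fan, graded so that linear forms have degree one. It is a sheaf of graded modules over the conewise polynomial functions, and hence over $S$. Facts (L1) and (L2) come from its construction [BBFK, BL]; see also [Kar, §1.2]. Fact (L3) is Karu's hard Lefschetz theorem [Kar, Theorem 0.1].

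* **(L1)** $\mathcal L([0])=\mathbb R$, and $\mathcal L([\sigma])$ is a graded free module over $S/\sigma^\perp S$.
* **(L2)** All restriction maps of $\mathcal L$ are surjective.
* **(L3)** On $IH=\mathcal L(\partial\Sigma)/(x_1,\dots,x_d)\mathcal L(\partial\Sigma)$, the map $x_{d+1}^{d-2i}\colon IH_i\to IH_{d-i}$ is bijective for $0\le i\le m$.

**Lemma 4.3.** *There is a graded $S$-linear surjection $\mathcal L(\partial\Sigma)\to A(\partial\Sigma)$.*

This is a combinatorial analogue of Weber's theorem that intersection homology maps onto pure homology [Web].

*Proof.* We construct a graded sheaf map $\varphi$ cone by cone, starting with $1\mapsto e_0$. Suppose it is defined on $\partial\sigma$. By (L1), the composite
$$\mathcal L([\sigma])\to\mathcal L(\partial\sigma)\to A(\partial\sigma)$$
lifts along the surjection $A([\sigma])\to A(\partial\sigma)$ of $S/\sigma^\perp S$-modules. This extends $\varphi$ to $[\sigma]$.

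We claim that for each $\sigma\in\partial\Sigma$ there is $s_\sigma\in\mathcal L([\sigma])$, of degree $\dim\sigma$ and vanishing on $\partial\sigma$, with $\varphi(s_\sigma)=e_\sigma$. Take $s_0=1$.

For $\sigma\ne0$, choose $\tau\lessdot\sigma$. Extend $s_\tau$ by zero to $\partial\sigma$, and then by (L2) to a section $s\in\mathcal L([\sigma])$ of the same degree. The element $\varphi(s)-e_\tau$ vanishes on $\partial\sigma$, so it lies in $S^\sigma e_\sigma$. Its degree is $\dim\sigma-1$, so it is zero. Put $s_\sigma=n_{\tau\sigma}s$. This section vanishes on $\partial\sigma$, because $n_{\tau\sigma}\in\tau^\perp$ annihilates $\mathcal L([\tau])$. Also $\varphi(s_\sigma)=n_{\tau\sigma}e_\tau=e_\sigma$ in $A([\sigma])$. This proves the claim.

Finally, extend $s_\sigma$ by zero to all cones of dimension at most $\dim\sigma$, and then by (L2) to a homogeneous section on $\partial\Sigma$. Its image is $e_\sigma$, since the components on higher-dimensional cones vanish for degree reasons. So every generator lies in the image. ∎

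**Lemma 4.4.** *Let $\theta_1,\dots,\theta_{d+1}$ be a basis of $V$ sufficiently close to the standard basis, and put $\bar A=A/(\theta_1,\dots,\theta_d)A$. Then:*

1. *$\bar A_{d-i}=\theta_{d+1}^{d-2i}\bar A_i$ for $0\le i\le m$;*
2. *$\theta_{d+1}^de_0\ne0$ in $\bar A$.*

*Proof.* Part 1 says that the map
$$(\theta_1,\dots,\theta_d,\theta_{d+1}^{d-2i})\colon A_{d-i-1}^{\oplus d}\oplus A_i\to A_{d-i}$$
is onto. This is an open condition on the basis. It holds for the standard basis by (L3) and Lemma 4.3, since $A$ and $A(\partial\Sigma)$ agree in degrees at most $d$.

For part 2, let $c\in V$ be orthogonal to $\theta_1,\dots,\theta_d$, with $\langle\theta_{d+1},c\rangle=1$. It is close to $(0,\dots,0,1)$, so it lies in the interior of $\Gamma$. For each $\tau\ne\Gamma$, choose $u$ exposing $\tau$ with $\langle u,c\rangle=1$. Then $u-\theta_{d+1}\in\operatorname{span}(\theta_1,\dots,\theta_d)$, so in $\bar A$
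$$\theta_{d+1}e_\tau=ue_\tau=\sum_{\tau\lessdot\sigma}\langle u,n_{\tau\sigma}\rangle e_\sigma.$$
All these coefficients are positive. Hence $\theta_{d+1}^{d+1}e_0$ is a positive multiple of $e_\Gamma$. The vector $c$ lies in the span of no proper face, so Lemma 4.2 applies with $r=d+1$. It gives $e_\Gamma\ne0$ in $\bar A$, and part 2 follows. ∎

### 4.3. Standard monomials

A *monomial* is a formal expression $\mu=y^ae_\sigma$ with $a\in\mathbb Z_{\ge0}^{d+1}$, in variables $y_1,\dots,y_{d+1}$. Its degree is $|a|+\dim\sigma$. We consider only monomials of degree at most $d$.

Fix any total order on the faces. For monomials of equal degree, write $y^ae_\sigma\prec y^be_\tau$ if $a$ is lexicographically *larger* than $b$, or if $a=b$ and $\sigma$ precedes $\tau$. Multiplication by a variable preserves this order.

Let $\mathbb K=\mathbb R(t_{pl})$, where the $t_{pl}$ are $(d+1)^2$ indeterminates, and put $\theta_p=\sum_lt_{pl}x_l$. Substituting $\theta_p$ for $y_p$ gives $\mu(\theta)\in A\otimes_{\mathbb R}\mathbb K$. Call $\mu$ *standard* if $\mu(\theta)$ is not in the $\mathbb K$-span of the $\nu(\theta)$ with $\nu\prec\mu$.

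This notion depends on the ranks of finitely many matrices. So a generic real basis $\theta$ gives the same standard monomials, and we may choose such a basis to satisfy Lemmas 4.2 and 4.4.

**Lemma 4.5.**

* **(a)** *If $y_p\mu$ is standard, so is $\mu$.*
* **(b)** *If $y_q\mu$ is standard and $p<q$, so is $y_p\mu$.*
* **(c)** *For $1\le r\le d$, exactly $F_r$ standard monomials of degree $r$ involve only $y_r,\dots,y_{d+1}$.*
* **(d)** *If $y^ae_\sigma$ is standard, then $2\dim\sigma+a_{d+1}\le d$.*
* **(e)** *Every $y^ae_0$ with $|a|\le d$ is standard.*

*Proof.* (a) A relation showing that $\mu$ is nonstandard can be multiplied by $\theta_p$.

(b) Suppose that $(y_p\mu)(\theta)=\sum_{\nu\prec y_p\mu}c_\nu\,\nu(\theta)$ with $c_\nu\in\mathbb K$. Apply the derivation $\sum_lt_{ql}\,\partial/\partial t_{pl}$, which sends $\theta_p$ to $\theta_q$ and kills the other $\theta$'s. The left side becomes a positive integer multiple of $(y_q\mu)(\theta)$. The right side becomes a combination of the $\nu(\theta)$ and, for $\nu$ divisible by $y_p$, the $(\nu y_q/y_p)(\theta)$. All these monomials precede $y_q\mu$. So $y_q\mu$ is nonstandard.

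(c) The monomials of degree $r$ involving one of $y_1,\dots,y_{r-1}$ form an initial segment of the order. They span $((\theta_1,\dots,\theta_{r-1})A)_r$. The standard monomials outside this segment therefore give a basis of the quotient. Apply Lemma 4.2.

(d) Let $i=\dim\sigma$. For $i=0$ the claim is just the bound on the degree.

If $i>m$, Lemma 4.4 gives $\bar A_i=\theta_{d+1}^{2i-d}\bar A_{d-i}$. So $e_\sigma$ is a combination of monomials with nonzero exponent vector, and is nonstandard.

If $1\le i\le m$, Lemma 4.4 gives $\bar A_{d+1-i}=\theta_{d+1}^{d+2-2i}\bar A_{i-1}$. So $A_{d+1-i}$ is spanned by monomials divisible by one of $y_1,\dots,y_d,\,y_{d+1}^{d+2-2i}$. These all precede $y_{d+1}^{d+1-2i}e_\sigma$, which is therefore nonstandard.

In both cases the claim now follows from (a).

(e) Every monomial preceding $y_{d+1}^de_0$ involves one of $y_1,\dots,y_d$. So $y_{d+1}^de_0$ is standard by part 2 of Lemma 4.4. Now apply (b) and (a). ∎

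### 4.4. Counting

Define the *level* of $y^ae_\sigma$ to be $\dim\sigma+a_{d+1}$. For $0\le k\le d-1$ and $0\le j\le d$, let $X_j^k$ be the set of standard monomials $y^ae_\sigma$ with $\sigma\ne0$ that have degree $d-k$, have level $j$, and involve only $y_{d-k},\dots,y_{d+1}$.

This set is empty if $j>d-k$. Otherwise its elements have the form
$$z\,y_{d+1}^{\,j-\dim\sigma}e_\sigma,\tag{6}$$
where $z$ is a monomial of degree $d-k-j$ in the $k+1$ variables $y_{d-k},\dots,y_d$.

There are $\binom{d+1}{k+1}$ monomials of degree $d-k$ in $k+2$ variables. So Lemma 4.5(c) and (e) give
$$F_{d-k}-\binom{d+1}{k+1}=\sum_{j=0}^d|X_j^k|.\tag{7}$$

Now fix $0\le k<\lceil d/2\rceil$; note that $k\le d-2$. Put $\eta_j=|X_j^k|\big/\binom{d-j}{k}$ for $j\le d-k$, and $\eta_j=0$ for $d-k<j\le d$. Thus $|X_j^k|=\eta_j\binom{d-j}{k}$ for all $j$.

**Lemma 4.6.** *For all $j$, we have $|X_j^{k+1}|\ge\eta_j\binom{d-j}{k+1}$.*

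*Proof.* We may assume $p=d-k-j\ge1$, since otherwise the right side is zero. Fix $\sigma$. In (6), write $z=y_{c_1}\cdots y_{c_p}$ with $d-k\le c_1\le\dots\le c_p\le d$. Encode $z$ bijectively by the $p$-element set
$$\{c_s+s-(d-k):1\le s\le p\}\subset\{1,\dots,d-j\}.$$
Deleting the $t$-th element gives the set that encodes, with $k+1$ in place of $k$, the monomial
$$z'=y_{c_1-1}\cdots y_{c_{t-1}-1}\,y_{c_{t+1}}\cdots y_{c_p}.$$
By Lemma 4.5(a) and (b), replacing $z$ by $z'$ in (6) gives an element of $X_j^{k+1}$.

Each $(p-1)$-subset of $\{1,\dots,d-j\}$ lies in exactly $k+1$ subsets of size $p$. Double counting and summing over $\sigma$ give
$$(k+1)|X_j^{k+1}|\ge(d-k-j)|X_j^k|,$$
which is the claim. ∎

**Lemma 4.7.** *For $0\le j\le m$, we have $\eta_j\ge\eta_{d-j}$.*

*Proof.* We may assume $j\ge k$, since otherwise $\eta_{d-j}=0$. Fix a face $\sigma$ that occurs in $X_{d-j}^k$. By Lemma 4.5(d), $\dim\sigma\le j$. For $j\le l\le d-j$, let $Z_l$ be the set of monomials $z$ in $y_{d-k},\dots,y_d$ with $z\,y_{d+1}^{\,l-\dim\sigma}e_\sigma\in X_l^k$.

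Let $j\le l<d-j$. By Lemma 4.5(b), $y_cZ_{l+1}\subset Z_l$ for $d-k\le c\le d$. Give each pair $(z,c)$ with $z\in Z_{l+1}$ a weight equal to the exponent of $y_c$ in $y_cz$. For fixed $z$, the weights sum to $(d-k-l-1)+(k+1)=d-l$. For a fixed product $y_cz$, they sum to at most its degree $d-k-l$. Thus $(d-l)|Z_{l+1}|\le(d-k-l)|Z_l|$, that is,
$$\frac{|Z_{l+1}|}{\binom{d-l-1}{k}}\le\frac{|Z_l|}{\binom{d-l}{k}}.$$
Chain these inequalities and sum over $\sigma$. ∎

*Proof of Theorem B.* Put
$$\lambda=\frac{\rho(d,k+1)}{\rho(d,k)},\qquad w_j=\binom{d-j}{k+1}-\lambda\binom{d-j}{k}.$$
By (7) and Lemma 4.6,
$$\left[F_{d-k-1}-\binom{d+1}{k+2}\right]-\lambda\left[F_{d-k}-\binom{d+1}{k+1}\right]\ \ge\ \sum_{j=0}^d\eta_jw_j.\tag{8}$$

As in Nikulin's argument, we pair $j$ with $d-j$. Write $B(j)=\binom jk$, so that $(k+1)\binom{j}{k+1}=(j-k)B(j)$. For $0\le j\le m$ we have $B(d-j)>0$, and we set
$$\kappa_j=\frac{jB(j)+(d-j)B(d-j)}{B(j)+B(d-j)}=\frac d2+\left(\frac d2-j\right)\frac{B(d-j)-B(j)}{B(d-j)+B(j)}.$$
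Both factors of the last product are nonnegative and nonincreasing in $j$. Hence $\kappa_j\ge\kappa_m$ and $d/2\le\kappa_m\le d-m$. The definition of $\rho$ gives
$$(k+1)\lambda=\kappa_m-k.\tag{9}$$
Therefore, for $j\le m$,
$$(k+1)w_j=(d-j-\kappa_m)B(d-j)\ge0,$$
$$(k+1)(w_j+w_{d-j})=(\kappa_j-\kappa_m)\bigl(B(j)+B(d-j)\bigr)\ge0.$$
Lemma 4.7 now yields
$$\eta_jw_j+\eta_{d-j}w_{d-j}\ge\eta_{d-j}(w_j+w_{d-j})\ge0.$$
When $d$ is even, the unpaired middle term has $w_m=0$. So the right side of (8) is nonnegative.

Since $F_{d-k}=f_{d-k-1}(P)=f_k(P^*)$, this proves $\tilde f_{k+1}\ge\lambda\tilde f_k$ for the polar $P^*$, and hence for every $d$-polytope. Clearly $\tilde f_0\ge0$, so the first chain follows. Finally,
$$\binom{d+1}{k+2}-\lambda\binom{d+1}{k+1}=\sum_{j=0}^dw_j\ge0.$$
Adding this inequality gives $f_{k+1}\ge\lambda f_k$, which is the second chain. ∎

*Proof of Corollary C.* Let $d\ge3$ and $0\le k<\lceil(d-1)/4\rceil$, so that $d\ge4k+2$. By (9),
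$$\lambda\ge\frac{d/2-k}{k+1}\ge1.$$
Theorem B then gives $\tilde f_{k+1}\ge\tilde f_k$, that is,
$$f_{k+1}-f_k\ge\binom{d+1}{k+2}-\binom{d+1}{k+1}.$$
The right side is positive because $d>2k+2$. The decreasing chain follows by polarity.

For $d=6$ we obtain $f_0<f_1<f_2$ and $f_3>f_4>f_5$, and in fact $f_2\ge f_1+14$. So the $f$-vector is unimodal, whichever of $f_2$ and $f_3$ is larger. ∎
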